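\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\ve}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\def\Pr{\mathbb{P}}
\newcommand{\er}{\mathbb{R}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}

\begin{document}

\title{\bf On Chevet's inequality for Bernoulli matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide whether Chevet's inequality, which describes the norm of a Gaussian matrix acting between two arbitrary normed spaces, extends to matrices of independent signs. It does so up to a factor of order $\log^*$ of the smaller dimension, and this factor is optimal. We also give a two-sided estimate with universal constants and show that nothing is lost when one of the two norms is symmetric.
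\end{abstract}

\section{Introduction and Notation}

Matrices with independent identically distributed entries are a basic source of operators in the local theory of Banach spaces, in compressed sensing and in combinatorics. In most applications one has to know the size of such a matrix with respect to a pair of norms which is dictated by the problem and is rarely Euclidean.

Let $\Xi=(\xi_{ij})_{i\le m,j\le n}$ be a matrix of independent copies of a symmetric random variable $\xi$. For a bounded set $U\subset\er^{m\times n}$ put
\[
X_u:=\sum_{i,j}u_{ij}\xi_{ij},\qquad b_\xi(U):=\Ex\sup_{u\in U}|X_u|.
\]
For nonempty bounded sets $S\subset\er^m$ and $T\subset\er^n$ let $S\otimes T$ be the set of all matrices $s\otimes t=(s_it_j)$ with $s\in S$, $t\in T$. If $T$ is the unit ball of a space $E$ and $S$ is the unit ball of $F^*$, then $b_\xi(S\otimes T)=\Ex\|\Xi\colon E\to F\|$. We may bound this from below by freezing one of the two variables. Namely $c_\xi(S,T)\le 2b_\xi(S\otimes T)$, where
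\[
c_\xi(S,T):=\sup_{t\in T}b_\xi(S\otimes t)+\sup_{s\in S}b_\xi(s\otimes T)
=\sup_{t\in T}\Ex\|\Xi t\|_F+\sup_{s\in S}\Ex\|\Xi^{\mathrm T}s\|_{E^*}.
\]
This quantity is much easier to handle, since it involves only norms of vectors with i.i.d.\ coordinates.

For Gaussian entries the trivial bound is sharp. The inequality of Chevet \cite{Ch}, see also \cite[Theorem 3.20]{LT}, is equivalent by rotation invariance to the statement that
\begin{equation}
\label{eq:chevet}
b_\xi(S\otimes T)\le K\,c_\xi(S,T)\qquad\mbox{for all }m,n,S,T,
\end{equation}
with a universal constant $K$. Adamczak, Lata{\l}a, Litvak, Pajor and Tomczak-Jaegermann \cite{ALLPT} found an upper bound of Chevet type for exponential entries. Lata{\l}a and Strzelecka \cite{LS1} proved two-sided bounds for Weibull entries, $\Pr(|\xi|>x)=\exp(-x^r)$, with $1\le r\le2$, and their result amounts to \eqref{eq:chevet} for these laws. In \cite{LS2} they determined the $\ell_p\to\ell_q$ norms for all entries with regularly growing moments, signs included. Their formula says that \eqref{eq:chevet} holds for such entries as long as $S$ and $T$ are $\ell_{q^*}$ and $\ell_p$ balls.

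For general sets the case of Bernoulli entries, $\Pr(\xi=\pm1)=1/2$, has to our knowledge remained open. In this case we drop the subscript $\xi$. The usual comparison of Bernoulli and Gaussian sums gives \eqref{eq:chevet} with $K$ of order $\sqrt{\log(m+n)}$. There is a good reason to hope for a universal constant. Fernique proved an inequality of the same shape for Gaussian vector-valued Fourier series, and Bednorz and Lata{\l}a \cite{BL} transferred it to signs with the help of their solution of the Bernoulli conjecture. The general question of when a process on a product set is controlled by its sections was then studied by Bednorz \cite{Be}.

Our main result shows that \eqref{eq:chevet} is false for signs, but only barely. Here $\log^*x$ is the least $r\ge1$ such that the $r$-fold iterated logarithm of $x$ is at most $1$, and $L$ denotes a universal constant.

\begin{thm}
\label{th:main}
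i) For all nonempty bounded sets $S\subset\er^m$ and $T\subset\er^n$,
\[
b(S\otimes T)\le L\log^*(\min\{m,n\})\,c(S,T).
\]
ii) For every $n$ there exist unit balls $S,T$ of norms on $\er^n$, with $S$ unconditional, such that
\[
b(S\otimes T)\ge\frac1L(\log^*n)\,c(S,T).
\]
\end{thm}

The obstruction is always carried by very few points, so one additional term restores universal constants. Put
\[
\beta_{S,T}(q):=\sup\{b(S_0\otimes T_0)\colon\ S_0\subset S,\ T_0\subset T,\ 1\le|S_0|,|T_0|\le q\},
\]
with $\beta_{S,T}(q)=0$ for $q<1$.

\begin{thm}
\label{th:two}
Let $S,T$ be bounded sets and let $d\ge1$ be the smaller of the dimensions of their linear spans. Then
\[
\frac13\big(c(S,T)+\beta_{S,T}(\log d)\big)\le b(S\otimes T)\le Lc(S,T)+2\beta_{S,T}(\log d).
\]
\end{thm}

Let us explain where these results come from. The theorem of \cite{BL} splits a Bernoulli process into a Gaussian part and a part bounded in $\ell^1$. For a fixed $t$ we may apply it to $S\otimes t$, but the splitting depends on $t$, because $\sum_jt_j\xi_{ij}$ may resemble a sign, a Gaussian variable, or anything in between. The difficulty is to make the splittings for different $t$ cooperate.

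To do this we borrow two ideas from the proof in \cite{BL}. The first is to remove coordinates before distances are measured. At the $k$-th level of chaining we are allowed $2^{2^k}$ approximating points, and we may in addition discard any $2^k$ coordinates of the error. The second is to let the distance depend on the piece of the index set that is being partitioned. After the removal, the size of $x\otimes t$ depends on $t$ essentially only through a short list of numbers, which we call the profile of $t$. About $4^h$ profiles suffice for all levels up to $h$. At level $k$ we can therefore afford to separate all the profiles that matter up to a level of order $2^k$. This entire range of levels costs only $Lc(S,T)$, and $\log^*$ counts the ranges.

The example in part ii) shows that the ranges really add up. Its index set is a tree, in which the choice made at one step determines the profile that is needed to gain at the next step. No fixed vector $t$ can anticipate these choices.

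Call a set \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. Symmetry of just one of the two sets removes the obstruction.

\begin{cor}
\label{cor:sym}
If $S$ is symmetric and $T$ is arbitrary, then $b(S\otimes T)\le Lc(S,T)$.
\end{cor}

For signs this extends the theorem of \cite{LS2} to operators between any symmetric space and any normed space. By Theorem \ref{th:main} ii), symmetry cannot be weakened to unconditionality. We will also see that a subgaussian law satisfies \eqref{eq:chevet} only if its moments grow exactly like the Gaussian ones (Theorem \ref{th:laws}). In particular the restriction $r\le2$ in \cite{LS1} is necessary for \eqref{eq:chevet}.

\medskip

In Section \ref{sec:est} we put the Bernoulli theorem in the form that we need. Profiles are introduced in Section \ref{sec:prof} and are used in Section \ref{sec:red} to pass from $S$ and $T$ to much smaller sets. Section \ref{sec:tree} contains the example, and Section \ref{sec:proofs} completes the proofs of the results stated above. Higher moments and other distributions are treated in Section \ref{sec:appl}. We close with two questions.

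\medskip

\noindent{\bf Notation.} The value of $L$ may differ between occurrences. Logarithms are to base $2$, and $N_k:=2^{2^k}$. We write $\|x\|_p$ for the $\ell^p$ norm of a vector, matrices being viewed as vectors, and $\|Y\|_p$ for the $L^p$ norm of a random variable. If $\cala_k$ is a partition, then $A_k(u)$ is its element containing $u$.

\section{Estimates for Bernoulli processes}
\label{sec:est}

In this section $I$ is a finite set, $(\ve_i)_{i\in I}$ are independent signs, $X_u=\sum_iu_i\ve_i$ and $b(U)=\Ex\sup_{u\in U}|X_u|$ for $U\subset\er^I$. We recall Khintchine's inequality $\Ex|X_u|\ge\|u\|_2/\sqrt2$ and the bound $\Pr(|X_u|>\lambda\|u\|_2)\le2e^{-\lambda^2/2}$.

For integers $l,k\ge0$ define
\[
\sigma_l(x):=\min\{\|x-y\|_2\colon\ |\mathrm{supp}\,y|\le l\},\qquad
\delta_k(x):=2^{k/2}\sigma_{2^k}(x).
\]
Thus $\sigma_l(x)$ is the Euclidean norm of what is left of $x$ after its $l$ largest coordinates are removed. Clearly $\sigma_{l+l'}(x+y)\le\sigma_l(x)+\sigma_{l'}(y)$, and so
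\begin{equation}
\label{eq:tri}
\delta_{k+1}(x+y)\le\sqrt2\,(\delta_k(x)+\delta_k(y)),\qquad
\delta_k(x+y)\le\delta_k(x)+2^{k/2}\|y\|_2.
\end{equation}

\begin{lem}
\label{lem:l1}
For every $x$ we have $\sum_{k\ge0}\delta_k(x)\le L\|x\|_1$.
\end{lem}

\begin{proof}
Let $(x_i^*)$ be the nonincreasing rearrangement of $(|x_i|)$, continued by zeros. Splitting it into dyadic blocks gives $\sigma_{2^k}(x)\le\sum_{l\ge k}2^{l/2}x^*_{2^l}$. Hence $\sum_k\delta_k(x)\le L\sum_l2^lx^*_{2^l}\le L\|x\|_1$.
\end{proof}

The one deep result that we use is the Bernoulli theorem \cite[Theorem 1.1]{BL}. We state it with the majorizing measure theorem \cite{Ta1,Ta2} already applied to the Gaussian part.

\begin{thm}[Bednorz--Lata{\l}a]
\label{th:BL}
For every finite $U\subset\er^I$ there are decompositions $u=u^1+u^2$, $u\in U$, and partitions $(\cala_k)_{k\ge0}$ of $U$ with $|\cala_k|\le N_k$ such that
\[
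\|u^1\|_1+\sum_{k\ge0}2^{k/2}\Delta_k(u)\le Lb(U)\qquad\mbox{for all }u\in U,
\]
where $\Delta_k(u):=\max\{\|v^2-w^2\|_2\colon\ v,w\in A_k(u)\}$.
\end{thm}

The next two propositions describe $b(U)$ by means of the quantities $\delta_k$ alone. They are a convenient variant of the descriptions by truncated distances in \cite[Section 3]{BL} and \cite[Chapters 9 and 10]{Ta2}. For a recent information-theoretic description see \cite{LZ}.

\begin{prop}
\label{prop:lower}
For every finite $U\subset\er^I$ there are partitions $\cala_k$ of $U$ with $|\cala_k|\le N_k$ and functions $f_k\colon U\to[0,\infty)$, $k\ge0$, such that for all $u\in U$ and $v\in A_k(u)$:\\
i) $\sum_{l\ge0}f_l(u)\le Lb(U)$,\\
ii) if $f_k(v)\le f_k(u)$, then $\delta_{k+1}(u-v)\le3f_k(u)$,\\
iii) $\sum_{l\le k}\delta_l(u-v)\le Lb(U)$.
\end{prop}

\begin{proof}
Take the partitions of Theorem \ref{th:BL} and put $f_k(u):=\delta_k(u^1)+2^{k/2}\Delta_k(u)$. Part i) follows from Lemma \ref{lem:l1}. By \eqref{eq:tri},
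\[
\delta_{k+1}(u-v)\le\sqrt2\,\big(\delta_k(u^1)+\delta_k(v^1)+2^{k/2}\Delta_k(u)\big)\le\sqrt2\,(f_k(u)+f_k(v)),
\]
which gives ii). Finally $\delta_l(u-v)\le\delta_l(u^1-v^1)+2^{l/2}\Delta_k(u)$. We sum over $l\le k$ and use Lemma \ref{lem:l1} again to get iii).
\end{proof}

\begin{prop}
\label{prop:upper}
Let $U\subset\er^I$ be finite. Suppose that for every $k\ge0$ a map $v_k\colon U\to\er^I$ takes at most $N_k^{12}$ values. Then
\[
b(U)\le L\max_{u\in U}\Big(\|u\|_2+\sum_{k\ge0}\delta_{k+3}(u-v_k(u))\Big).
\]
\end{prop}

\begin{proof}
Fix $u$ and write $v_k=v_k(u)$. Choose $y_k$ which differs from $v_k$ in at most $2^{k+3}$ coordinates and satisfies
\[
\|u-y_k\|_2=r_k:=\sigma_{2^{k+3}}(u-v_k).
\]
Put $y_{-1}=v_{-1}=0$, $r_{-1}=\|u\|_2$ and $x_k:=y_k-y_{k-1}$. Since $y_k=u$ for large $k$, we have $u=\sum_{k\ge0}x_k$. Moreover $\|x_k\|_2\le r_k+r_{k-1}$.

Let $z_k$ be the vector $v_k-v_{k-1}$ with its $2^{k+4}$ largest coordinates replaced by zeros, ties being broken by a fixed rule. As $u$ varies, $z_k$ stays in a set $W_k$ of at most $N_k^{24}$ elements. The vectors $x_k$ and $v_k-v_{k-1}$ differ in at most $2^{k+4}$ coordinates, so
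\[
\|z_k\|_2=\sigma_{2^{k+4}}(v_k-v_{k-1})\le\|x_k\|_2.
\]
The vector $x_k-z_k$ has at most $2^{k+5}$ nonzero coordinates, and therefore
\[
\|x_k-z_k\|_1\le2^{(k+5)/2}\cdot2\|x_k\|_2\le12\cdot2^{k/2}\|x_k\|_2.
\]
Let $Z$ be the least nonnegative number such that $|X_z|\le Z2^{k/2}\|z\|_2$ for all $k$ and all $z\in W_k$. Then $\Pr(Z>\lambda)\le\sum_k2N_k^{24}\exp(-\lambda^22^{k-1})$, whence $\Ex Z\le L$. It remains to take the supremum over $u$ and the expectation in
\[
|X_u|\le\sum_{k\ge0}\big(\|x_k-z_k\|_1+|X_{z_k}|\big)\le(12+Z)\sum_{k\ge0}2^{k/2}(r_k+r_{k-1}).
\qedhere
\]
\end{proof}

\section{Profiles}
\label{sec:prof}

We now examine how $\delta_k(x\otimes t)$ depends on $t$. Removing entries from the matrix $x\otimes t$ row by row, we see that
\begin{equation}
\label{eq:rows}
\sigma_l(x\otimes t)^2=\min\Big\{\sum_ix_i^2\sigma_{l_i}(t)^2\colon\ l_i\in\{0,1,2,\ldots\},\ \sum_il_i\le l\Big\}.
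\end{equation}

Fix an integer $h\ge1$ and let $D_h:=\{0,1,2,4,\ldots,2^h\}$. For $y\in[0,1]$ let $[y]$ be the smallest of the numbers $1,2^{-1},\ldots,2^{-h}$ which is at least $y$. Then $y\le[y]\le2y+2^{-h}$. The \emph{profile of order $h$} of a vector $t$ with $\|t\|_2\le1$ is the sequence
\[
\big([\sigma_l(t)]\big)_{l\in D_h}.
\]

\begin{lem}
\label{lem:prof}
i) There are at most $4^{h+1}$ profiles of order $h$.\\
ii) If $t$ and $t'$ have the same profile of order $h$, then for every $x$ and every $0\le k\le h$,
\[
\delta_{k+1}(x\otimes t')\le3\delta_k(x\otimes t)+2^{(k+1)/2-h}\|x\|_2.
\]
The same holds with the order of the factors reversed.
\end{lem}

\begin{proof}
A profile is a nonincreasing sequence of length $h+2$ with values in a set of $h+1$ elements. There are $\binom{2h+2}{h+2}\le4^{h+1}$ such sequences.

To prove ii), let $(l_i)$ attain the minimum in \eqref{eq:rows} for $l=2^k$. Let $l_i'$ be the least element of $D_h$ with $l_i'\ge l_i$. It exists because $l_i\le2^h$, and $l_i'\le2l_i$. Thus $\sum_il_i'\le2^{k+1}$ and
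\[
\sigma_{l_i'}(t')\le[\sigma_{l_i'}(t')]=[\sigma_{l_i'}(t)]\le2\sigma_{l_i}(t)+2^{-h}.
\]
By \eqref{eq:rows} and Minkowski's inequality,
\[
\sigma_{2^{k+1}}(x\otimes t')\le2\sigma_{2^k}(x\otimes t)+2^{-h}\|x\|_2.
\]
We multiply both sides by $2^{(k+1)/2}$.
\end{proof}

\section{Reduction to small sets}
\label{sec:red}

The following proposition is the central step of the upper bound. It is important that the term $b(S_0\otimes T_0)$ comes with coefficient $1$, since we are going to iterate.

\begin{prop}
\label{prop:red}
Let $h\ge5$ be an integer and let $S,T$ be nonempty finite sets with $\min\{|S|,|T|\}\le N_h$. Then there exist $S_0\subset S$ and $T_0\subset T$, each of at most $2^{12h+12}$ elements, such that
\[
b(S\otimes T)\le b(S_0\otimes T_0)+Lc(S,T).
\]
\end{prop}

\begin{proof}
We may assume that $|T|\le N_h$ and, by homogeneity, that $\max_{s\in S}\|s\|_2=\max_{t\in T}\|t\|_2=1$. Then $c:=c(S,T)\ge1$ by Khintchine's inequality. Let $k_0$ be the least integer with $2^{k_0}\ge2h+2$. We have
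\[
k_0<h,\qquad 4^{h+1}\le N_{k_0}\le2^{4h+4}.
\]
Divide each of the sets $S$ and $T$ into classes according to the profile of order $h$. By Lemma \ref{lem:prof} each set has at most $N_{k_0}$ classes. Fix a representative in every class, and denote by $\bar s$ and $\bar t$ the representatives of the classes of $s$ and $t$.

For every $t\in T$ apply Proposition \ref{prop:lower} to $S\otimes t$. This gives partitions $\cala_k^t$ of $S$ and functions $f_k^t$ on $S$. In the same way, for every $s\in S$ the set $s\otimes T$ gives partitions $\calb_k^s$ of $T$ and functions $g_k^s$ on $T$. In all these applications $b(U)\le c$.

For a pair $(s,t)\in S\times T$ we now define approximations $(s_k,t_k)$, $k\ge k_0$. Ties are broken by fixed orderings of $S$ and $T$.

If $k_0\le k<h$, let $s_k$ minimize $f_k^{\bar t}$ among the elements of $A_k^{\bar t}(s)$ which lie in the class of $s$. Let $t_k$ minimize $g_k^{\bar s}$ among the elements of $B_k^{\bar s}(t)$ which lie in the class of $t$. The point $s_k$ is determined by the two classes and by one element of $\cala_k^{\bar t}$. So it takes at most $N_{k_0}^2N_k\le N_k^3$ values, and the same is true of $t_k$.

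If $k\ge h$, let $t_k:=t$ and let $s_k$ minimize $f_k^t$ on $A_k^t(s)$. Now the pair $(s_k,t_k)$ takes at most $|T|N_k\le N_k^2$ values.

Let $S_0$ and $T_0$ be the sets of values of $s_{k_0}$ and $t_{k_0}$. Each has at most $N_{k_0}^3\le2^{12h+12}$ elements. Put
\[
u=u(s,t):=s\otimes t-s_{k_0}\otimes t_{k_0},\qquad U:=\{u(s,t)\colon\ s\in S,\ t\in T\}.
\]
It suffices to prove that $b(U)\le Lc$. For each element of $U$ we fix one pair $(s,t)$ which produces it, and we apply Proposition \ref{prop:upper} with
\[
v_k:=0\ \mbox{ for }k<k_0,\qquad v_k:=s_k\otimes t_k-s_{k_0}\otimes t_{k_0}\ \mbox{ for }k\ge k_0.
\]
The map $v_k$ takes at most $N_k^{12}$ values, and $\|u\|_2\le2\le2c$. It remains to bound $\sum_k\delta_{k+3}(u-v_k)$.

Suppose that $k<h$, that $s'$ lies in the class of $s$ and that $t'\in T$. We write
\[
s\otimes t-s'\otimes t'=(s-s')\otimes t+s'\otimes(t-t').
\]
We use \eqref{eq:tri}, and then Lemma \ref{lem:prof} ii) with $k+1$ in place of $k$, to replace the factor $t$ by $\bar t$ in the first term and the factor $s'$ by $\bar s$ in the second. Since $\|s-s'\|_2,\|t-t'\|_2\le2$, we get
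\begin{align}
\notag
\delta_{k+3}&(s\otimes t-s'\otimes t')\\
\label{eq:swap}
&\le L\Big(\delta_{k+1}\big((s-s')\otimes\bar t\,\big)+\delta_{k+1}\big(\bar s\otimes(t-t')\big)+2^{k/2-h}\Big).
\end{align}
Note that $\sum_{k<h}2^{k/2-h}\le L\le Lc$. We consider three ranges of $k$.

1. For $k<k_0$ we use \eqref{eq:swap} with $(s',t')=(s_{k_0},t_{k_0})$. As $s_{k_0}\in A_{k_0}^{\bar t}(s)$ and $t_{k_0}\in B_{k_0}^{\bar s}(t)$, Proposition \ref{prop:lower} iii) gives
\[
\sum_{k<k_0}\delta_{k+3}(u-v_k)\le Lc.
\]

2. For $k_0\le k<h$ we use \eqref{eq:swap} with $(s',t')=(s_k,t_k)$. By construction $f_k^{\bar t}(s_k)\le f_k^{\bar t}(s)$ and $g_k^{\bar s}(t_k)\le g_k^{\bar s}(t)$. Hence parts ii) and i) of Proposition \ref{prop:lower} give
\[
\sum_{k_0\le k<h}\delta_{k+3}(u-v_k)\le L\sum_{k_0\le k<h}\big(f_k^{\bar t}(s)+g_k^{\bar s}(t)+2^{k/2-h}\big)\le Lc.
\]

3. For $k\ge h$ we have $u-v_k=(s-s_k)\otimes t$. Since $\delta_{k+3}\le2\delta_{k+1}$, the same two parts give
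\[
\sum_{k\ge h}\delta_{k+3}(u-v_k)\le6\sum_{k\ge h}f_k^t(s)\le Lc.
\qedhere
\]
\end{proof}

\begin{cor}
\label{cor:red}
If $S,T$ are nonempty bounded sets and $\min\{|S|,|T|\}\le q$, where $2\le q<\infty$, then
\[
b(S\otimes T)\le\beta_{S,T}(\log q)+Lc(S,T).
\]
Consequently, for arbitrary nonempty bounded sets and every $q\ge2$,
\begin{equation}
\label{eq:rec}
\beta_{S,T}(q)\le\beta_{S,T}(\log q)+Lc(S,T).
\end{equation}
\end{cor}

\begin{proof}
Both $c$ and $\beta$ can only decrease when we pass to subsets. So we may assume that $S$ and $T$ are finite, and \eqref{eq:rec} follows from the first assertion.

Proposition \ref{prop:red} with $h=\max\{5,\lceil\log\log q\rceil\}$ produces sets of at most $q_1:=L(\log q)^{12}$ elements. A second application produces sets of at most $L(\log q_1)^{12}$ elements. This number is at most $\log q$ once $q$ exceeds a universal constant. For the remaining values of $q$ we use the trivial bound $b(S\otimes T)\le qc(S,T)$.
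\end{proof}

\section{Tree construction}
\label{sec:tree}

In this section $\xi$ is any symmetric random variable of variance $1$, and $k\ge2$ is an integer. Consider a finite rooted tree in which every leaf is at distance $k$ from the root. The vertices which are not leaves are called \emph{inner}. We number them $1,2,\ldots$, generation by generation, and identify them with their numbers.

The rows of the matrix are indexed by the vertices other than the root. To every inner vertex $\nu$ we attach a number $a_\nu>0$, a set $J_\nu$ of columns and a vector $t_\nu$ supported by $J_\nu$. The sets $J_\nu$ are disjoint. For inner vertices $\mu,\nu$ and a child $i$ of $\mu$ put
\[
Z_{i\nu}:=a_\mu\sum_{j\in J_\nu}t_{\nu,j}\,\xi_{ij},\qquad
Y_{\mu\nu}:=\max_{i\ \mathrm{child\ of}\ \mu}|Z_{i\nu}|.
\]
A \emph{branch} is a path $\nu_0,\nu_1,\ldots,\nu_k$ from the root to a leaf. We define
\begin{equation}
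\label{eq:sets}
S:=\Big\{\sum_{l<k}\pm a_{\nu_l}e_{\nu_{l+1}}\Big\},\qquad
T:=\Big\{\sum_{l<k}t_{\nu_l}\Big\},
\end{equation}
where all branches and all choices of signs are allowed and $(e_i)$ is the canonical basis.

\begin{lem}
\label{lem:tree}
Suppose that for every inner vertex $\nu$,
\begin{gather}
\tag{T1}
a_\nu\le2^{-\nu},\qquad\|t_\nu\|_2\le2^{-\nu},\\
\tag{T2}
\Ex\max_{i\ \mathrm{child\ of}\ \nu}Z_{i\nu}\ge\frac14,\qquad\Ex(Y_{\nu\nu}-2)_+\le\frac1k,\\
\tag{T3}
\sum_{\mu\ne\nu}\Ex Y_{\mu\nu}\le\frac8k.
\end{gather}
Then $b_\xi(S\otimes T)\ge k/4$ and $c_\xi(S,T)\le13$.
\end{lem}

\begin{proof}
Define a random branch by taking for $\nu_{l+1}$ a child $i$ of $\nu_l$ with the largest value of $Z_{i\nu_l}$. Let $s$ and $t$ be the corresponding vectors in \eqref{eq:sets}, with all signs positive. Then
\[
X_{s\otimes t}=\sum_{l,l'<k}Z_{\nu_{l+1}\nu_{l'}}.
\]
The branch depends only on the entries $\xi_{ij}$ for which $j\in J_\mu$, where $\mu$ is the parent of $i$. The terms with $l\ne l'$ involve other entries, so they have mean zero. For a vertex $\nu$ at distance $l$ from the root, the event $\{\nu_l=\nu\}$ is independent of the columns in $J_\nu$. Hence by (T2) each term with $l=l'$ has mean at least $1/4$. This proves the first assertion.

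Now fix $s\in S$. By (T1) we have $\|s\|_2\le1$ and
\[
b_\xi(s\otimes T)\le\sum_\nu\Ex|X_{s\otimes t_\nu}|\le\sum_\nu\|t_\nu\|_2\le1.
\]

Finally fix $t\in T$, given by a branch $(\nu_l)$, and let $s\in S$ be given by any branch $(\mu_l)$. Then $|X_{s\otimes t}|\le\sum_{l,l'<k}|Z_{\mu_{l+1}\nu_{l'}}|$. The terms with $\mu_l\ne\nu_{l'}$ add up to at most $\sum_{l'<k}\sum_{\mu\ne\nu_{l'}}Y_{\mu\nu_{l'}}$. The remaining terms have $l=l'$ and $\mu_l=\nu_l$. In all of them, except possibly the last one, we also have $\mu_{l+1}=\nu_{l+1}$. Therefore
\[
\sup_{s\in S}|X_{s\otimes t}|\le\sum_{l<k}\sum_{\mu\ne\nu_l}Y_{\mu\nu_l}
+\sum_{l<k}|Z_{\nu_{l+1}\nu_l}|+\max_{l<k}Y_{\nu_l\nu_l}.
\]
By (T3), (T1) and (T2) the three terms have expectations at most $8$, $1$ and $3$.
\end{proof}

\begin{prop}
\label{prop:tree}
For Bernoulli entries and every $k\ge2$ there exist $S\subset\er^m$, invariant under sign changes, and $T\subset\er^n$ such that
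\[
b(S\otimes T)\ge k/4,\qquad c(S,T)\le13,\qquad\log^*\max\{m,n\}\le Lk.
\]
\end{prop}

\begin{proof}
Put $M_\nu:=k^{4\nu}$. We give the inner vertex $\nu$ exactly $2^{M_\nu}$ children, and we set
\[
|J_\nu|:=M_\nu,\qquad t_\nu:=k^{-3\nu}\mathbf{1}_{J_\nu},\qquad a_\nu:=k^{-\nu}.
\]
Then $\|t_\nu\|_1=k^\nu$ and $\|t_\nu\|_2=k^{-\nu}$, so (T1) holds.

We have $Y_{\nu\nu}\le1$. With probability $1-(1-2^{-M_\nu})^{2^{M_\nu}}\ge1-1/e$ some child $i$ of $\nu$ has $\xi_{ij}=1$ for all $j\in J_\nu$, and then $Z_{i\nu}=1$. Since $1-2/e\ge1/4$, we get (T2).

If $\mu>\nu$ we use the $\ell^1$ bound $Y_{\mu\nu}\le a_\mu\|t_\nu\|_1=k^{\nu-\mu}$. If $\mu<\nu$ we use the standard bound for the maximum of $2^{M_\mu}$ subgaussian variables,
\[
\Ex Y_{\mu\nu}\le2\sqrt{M_\mu}\,a_\mu\|t_\nu\|_2=2k^{\mu-\nu}.
\]
Thus $\sum_{\mu\ne\nu}\Ex Y_{\mu\nu}\le3/(k-1)\le8/k$, which is (T3). So Lemma \ref{lem:tree} applies.

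Let $n_l$ be the number of vertices at distance at most $l$ from the root. Then $n_0=1$ and $n_{l+1}\le1+n_l2^{k^{4n_l}}$. Hence $\log^*n_{l+1}\le\log^*\max\{n_l,k\}+L$, and so $\log^*n_k\le Lk$. The matrix has at most $n_k$ rows and at most $n_kk^{4n_k}$ columns.
\end{proof}

\section{Proofs of the Main Results}
\label{sec:proofs}

Throughout this section $c=c(S,T)$ and $\beta=\beta_{S,T}$. We may assume that neither set is equal to $\{0\}$.

\begin{proof}[Proof of Theorem \ref{th:two}]
The lower bound is clear. For the upper bound assume that the span of $T$ has dimension $d$, and equip it with the norm whose unit ball is the closed absolutely convex hull of $T$. By the volumetric estimate, $T$ has a $1/2$-net $T'\subset T$ with $|T'|\le5^d$. Every linear functional $\varphi$ satisfies
\[
\sup_T|\varphi|\le\max_{T'}|\varphi|+\frac12\sup_T|\varphi|.
\]
Hence $b(S\otimes T)\le2b(S\otimes T')$, and Corollary \ref{cor:red} yields
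\[
b(S\otimes T)\le2\beta(3d)+Lc.
\]
If $d\le3$, then $\beta(3d)\le9c$. If $d\ge4$, then $\log(3d)\le d$, and two applications of \eqref{eq:rec} give $\beta(3d)\le\beta(\log d)+Lc$.
\end{proof}

Further applications of \eqref{eq:rec} show that $\log d$ in Theorem \ref{th:two} may be replaced by the $r$-fold iterated logarithm of $d$, if $L$ is replaced by $Lr$.

\begin{proof}[Proof of Theorem \ref{th:main}]
i) We start from Theorem \ref{th:two} and apply \eqref{eq:rec} until the argument of $\beta$ falls below $2$. This takes at most $\log^*d$ steps, and $\beta(q)\le c$ for $q<2$. Since $d\le\min\{m,n\}$, the claim follows.

ii) If $\log^*n$ is bounded by a universal constant, any pair of unit balls will do, because $c\le2b(S\otimes T)$. Otherwise we can choose $k\ge\max\{2,(\log^*n)/L\}$ so that the sets of Proposition \ref{prop:tree} fit into $\er^n$. We replace each of them by its absolutely convex hull, which changes neither $b(S\otimes T)$ nor $c(S,T)$. Then we add to each a small Euclidean ball, which changes both quantities as little as we wish.
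\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
By Theorem \ref{th:two} it is enough to show that $\beta(\log m)\le Lc$. Let $l:=\lfloor\sqrt m\rfloor$. Fix $s\in S$ and $t\in T$, and write $s=s'+s''$, where $s'$ consists of the $l$ largest coordinates of $s$.

Since $S$ is invariant under sign changes,
\[
c\ge b(S\otimes t)\ge\sum_i|s_i|\,\Ex\Big|\sum_jt_j\xi_{ij}\Big|\ge\frac1{\sqrt2}\|s\|_1\|t\|_2.
\]
As $\|s''\|_2\le\|s\|_1/\sqrt l$, this gives $\Ex|X_{s''\otimes t}|\le c\sqrt{2/l}$.

The convex hull of $S$ contains $l$ permuted copies of $s'$ with disjoint supports. So the maximum $Y^*$ of $l$ independent copies of $Y:=|X_{s'\otimes t}|$ satisfies $\Ex Y^*\le c$. For $\lambda\ge2c$ we have
\[
\Pr(Y^*>\lambda)\ge l\,\Pr(Y>\lambda)\Pr(Y^*\le\lambda)\ge\frac l2\Pr(Y>\lambda),
\]
and integration gives $\Ex(Y-2c)_+\le2c/l$.

Together these bounds show that $\Ex(|X_{s\otimes t}|-2c)_+\le4c/\sqrt l$ for every pair $(s,t)$. Consequently $\beta(\log m)\le2c+4c(\log m)^2/\sqrt l\le Lc$.
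\end{proof}

\section{Selected Applications}
\label{sec:appl}

We first observe that the loss in Theorem \ref{th:main} disappears if expectations are replaced by slightly higher moments.

\begin{cor}
Let the entries be Bernoulli, let $d$ be as in Theorem \ref{th:two}, and let $p\ge1$ satisfy $2^{2^p}\ge d$. Then
\[
\Big\|\sup_{s\in S,t\in T}|X_{s\otimes t}|\Big\|_p\le L\Big(\sup_{t\in T}\Big\|\sup_{s\in S}|X_{s\otimes t}|\Big\|_p
+\sup_{s\in S}\Big\|\sup_{t\in T}|X_{s\otimes t}|\Big\|_p\Big).
\]
\end{cor}

\begin{proof}
Let $w:=\sup_{s,t}\|X_{s\otimes t}\|_p$. By the theorem of Dilworth and Montgomery-Smith \cite{DM}, the left-hand side is at most $L(b(S\otimes T)+w)$. Moreover $\beta_{S,T}(\log d)\le(\log d)^{2/p}w\le4w$. Theorem \ref{th:two} now bounds the left-hand side by $L(c(S,T)+w)$, and both of these terms are dominated by the right-hand side.
\end{proof}

We turn to other distributions. The following comparison is standard.

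\begin{lem}
\label{lem:comp}
Let $r\ge2$ and $K\ge1$. Suppose that the $L^p$ norms of two symmetric variables $\xi$ and $\eta$ lie between $p^{1/r}/K$ and $Kp^{1/r}$ for all $p\ge2$. Then $b_\eta(U)\le K'b_\xi(U)$ for all $U$, where $K'$ depends only on $K$ and $r$.
\end{lem}

\begin{proof}
Chebyshev's inequality gives $\Pr(|\eta|>x)\le K_1\exp(-x^r/K_1)$ for $x>0$. The Paley--Zygmund inequality, applied to $|\xi|^p$, gives $\Pr(|\xi|>\|\xi\|_p/2)\ge\exp(-K_2p)$ for $p\ge2$. Taking $p=\max\{2,x^r/(K_1K_2)\}$ we obtain
\[
\Pr(|\eta|>x)\le K_3\Pr(K_3|\xi|>x)\qquad\mbox{for all }x>0.
\]
By \cite[Lemma 4.6]{LT}, such a domination of tails implies $b_\eta(U)\le K_3^2b_\xi(U)$.
\end{proof}

\begin{cor}
Theorem \ref{th:main} i), the upper bound in Theorem \ref{th:two} and Corollary \ref{cor:sym} hold for $\xi=\sum_l\alpha_l\ve_l$, where $\alpha\in\ell^2$ and $(\ve_l)$ are independent signs. Up to factors depending on the law, they hold for all bounded symmetric $\xi$ and for Weibull variables with $r>2$.
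\end{cor}

\begin{proof}
By approximation we may assume that $\alpha\ne0$ has finite support. Put $T':=\{t\otimes\alpha\colon t\in T\}$. Then $b_\xi(S\otimes T)=b(S\otimes T')$, and the same identity holds for $c$ and $\beta$. The spans of $T$ and $T'$ have the same dimension, and the proof of Theorem \ref{th:main} i) gives the factor $\log^*d$. This proves the first assertion.

For bounded $\xi$ the contraction principle gives $\|\xi\|_1b(U)\le b_\xi(U)\le\|\xi\|_\infty b(U)$. For the Weibull law take $\alpha_l=l^{1/r-1}$. By Hitczenko's estimate \cite{Hi}, $\|\sum_l\alpha_l\ve_l\|_p$ is comparable to
\[
\sum_{l\le p}\alpha_l+\sqrt p\Big(\sum_{l>p}\alpha_l^2\Big)^{1/2},
\]
which is of order $p^{1/r}$. So Lemma \ref{lem:comp} applies in both directions.
\end{proof}

The failure of \eqref{eq:chevet} is not special to signs. It occurs whenever the moments of the entries are not bounded below by a multiple of the Gaussian ones.

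\begin{thm}
\label{th:laws}
Let $\xi$ be symmetric with variance $1$. If \eqref{eq:chevet} holds with some finite $K$, then
\begin{equation}
\label{eq:super}
\inf_{p\ge2}\|\xi\|_p/\sqrt p>0.
\end{equation}
If $\xi$ is subgaussian, that is $\sup_{p\ge2}\|\xi\|_p/\sqrt p<\infty$, then \eqref{eq:super} is also sufficient for \eqref{eq:chevet}.
\end{thm}

\begin{proof}
Sufficiency follows from Lemma \ref{lem:comp} with $r=2$ and from Chevet's inequality for Gaussian entries.

Assume that \eqref{eq:super} fails, so that $\|\xi\|_p/\sqrt p\to0$ along a sequence $p\to\infty$. Fix $k\ge2$. We build a tree as in Section \ref{sec:tree}, in which the inner vertex $\nu$ has $\lfloor e^{p_\nu}\rfloor$ children and
\[
t_\nu:=\tau_\nu|J_\nu|^{-1/2}\mathbf{1}_{J_\nu},\qquad a_\nu:=\frac1{\tau_\nu\sqrt{p_\nu}}.
\]
Suppose that the parameters of all vertices $\mu<\nu$ are known. We choose those of $\nu$ in three steps.

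First we take $\tau_\nu\le2^{-\nu}$ so small that for all $\mu<\nu$,
\[
\Ex Y_{\mu\nu}\le e^{p_\mu}a_\mu\tau_\nu\le2^{-\nu}/k.
\]
Next we take $p_\nu$ in our sequence so large that $a_\nu\le2^{-\nu}$ and that for all $\mu<\nu$,
\[
\Ex Y_{\nu\mu}\le e\,a_\nu\|t_\mu\|_1\|\xi\|_{p_\nu}\le2^{-\nu}/k.
\]
We also require that (T2) holds with strict inequalities when the variables $Z_{i\nu}$ are replaced by $g_i/\sqrt{p_\nu}$, where $g_i$ are independent standard Gaussian variables. This is true for large $p_\nu$, since the maximum of the variables $g_i/\sqrt{p_\nu}$, and that of their absolute values, tend to $\sqrt2$ in $L^1$.

Finally we choose $|J_\nu|$. The variables $\sqrt{p_\nu}Z_{i\nu}$, where $i$ runs over the children of $\nu$, are independent normalized sums of $|J_\nu|$ copies of $\xi$. They are bounded in $L^2$, so the central limit theorem gives (T2) once $|J_\nu|$ is large. The estimates of the first two steps do not depend on this choice.

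Condition (T1) holds by construction. Condition (T3) holds because $\Ex Y_{\mu\nu}\le2^{-\max\{\mu,\nu\}}/k$ for $\mu\ne\nu$. Lemma \ref{lem:tree} shows that $K\ge k/52$, and $k$ was arbitrary.
\end{proof}

\section{Further Questions}

Theorem \ref{th:laws} identifies the subgaussian laws which satisfy Chevet's inequality. For heavier tails \eqref{eq:super} is not sufficient. Indeed, if $S$ and $T$ are $\ell^1$ balls, then \eqref{eq:chevet} forces the expected maxima of $n^2$ and of $n$ independent copies of $|\xi|$ to be comparable, which excludes polynomial tails.

\begin{prob}
Characterize the symmetric laws for which \eqref{eq:chevet} holds.
\end{prob}

The proof of Proposition \ref{prop:red} needs two things: a description of suprema by approximations with centers in the index set, and a bound on the number of profiles. For variables with log-concave tails, suprema were recently characterized by Hu, Wang and Wu \cite{HWW1,HWW2}, and their results may supply the first ingredient. We have not treated this case, nor the wider class of laws considered in \cite{LS2}.

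\begin{prob}
Do Theorem \ref{th:main} i) and Corollary \ref{cor:sym} hold, with constants depending only on $\alpha$, whenever $\|\xi\|_{2p}\le\alpha\|\xi\|_p$ for all $p\ge1$?
\end{prob}

\end{document}
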